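# Stability conditions over the whole stringy Kähler moduli space of the quintic threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth complex quintic threefold we construct a holomorphic family of Bridgeland stability conditions over the universal cover of the entire stringy Kähler moduli space. Its central charges are exactly the periods of the mirror quintic, and its monodromy is the predicted one. In particular, the Gepner point and the large volume region lie in the same component of the stability manifold. The main new tool is a version for stability conditions of Asano's contraction lemma from Lee–Yang theory.

## 1. Introduction

Let $X=\{W=0\}\subset\mathbb P^4$ be a smooth complex quintic with hyperplane class $H$. Orlov [Or] identified $D^b(X)$ with the category of graded matrix factorizations of $W$. Derived Knörrer periodicity, due to Isik and Shipman and extended by Hirano [Hi], explains this as the passage between two phases of one gauged Landau–Ginzburg model.

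Physics predicts that the two phases are joined by a continuous family of theories, each with its own stable objects. The parameter space is the *stringy Kähler moduli space*
$$\mathcal M_K=[\{\psi\in\mathbb C:\psi^5\ne1\}/\mu_5].$$
Its special points are the large volume limit $\psi=\infty$, the conifold point $\psi^5=1$ and the Gepner point $\psi=0$. Following Douglas, Aspinwall [Asp] and Bridgeland [Br3], one expects an embedding
$$\mathcal M_K\longrightarrow[\operatorname{Aut}D^b(X)\backslash \operatorname{Stab}(X)/\mathbb C]$$
whose central charges are the mirror periods. The monodromies at the three points should be $\otimes\mathcal O(1)$, the spherical twist $T_{\mathcal O}$, and $\tau=T_{\mathcal O}\circ(\otimes\mathcal O(1))$. See [To2, §3.2] and [Li1, §1].

**Previous results.**

- Bayer and Macrì [BM] proved the analogous statement for the noncompact threefold $K_{\mathbb P^2}$.
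- Li [Li1] constructed stability conditions on $X$ in a region containing the large volume limit. He later constructed them on all smooth projective varieties [Li3].
- Toda [To1, To2] conjectured a stability condition at the Gepner point. One was constructed in 2026 for the quintic in [OAI], and for all hypersurfaces by Aravena, Liu and Tevelev [ALT]. See also Wu [Wu].
- Nordskova [No] and Ouchi–Yoshida [OY] showed that $\operatorname{Stab}(X)$ can be disconnected.

To my knowledge, it was not known whether the Gepner point can be joined to the large volume region at all. Nor had the predicted family been constructed for any compact simply connected Calabi–Yau threefold.

**The result.** Put $z=e^{2\pi iu}$ and $\psi=e^{-2\pi iu/5}$, so that the conifold points are $u\in\mathbb Z$. For $\operatorname{Im}u\ge0$ the central charge prescribed by mirror symmetry (cf. [Ho]) is
$$Z_u(E)=\int_X \operatorname{ch}(E^\vee)\operatorname{td}(X)\,e^{uH}\sum_{n\ge0}A\Big(n+\frac{H}{2\pi i}\Big)z^n,\qquad A(s)=\frac{\Gamma(1+5s)}{5^{5s}\,\Gamma(1+s)^5}.\tag{1}$$
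It solves the Picard–Fuchs equation of the mirror quintic and continues analytically to
$$\Omega=\mathbb C\setminus\big((-\infty,-1]\cup[0,\infty)\big).$$
Let $\operatorname{Stab}(X)$ be the space of numerical stability conditions with the support property.

**Theorem A.** *For every smooth quintic $X$ there is a holomorphic map $\Omega\to\operatorname{Stab}(X)$, $u\mapsto\sigma_u$, with central charge $Z_u$ and the following properties.*

1. *For $\operatorname{Im}u>0$ we have $\sigma_{u+1}=\sigma_u\otimes\mathcal O(1)$. For $\operatorname{Im}u\ge1$, $\sigma_u$ belongs to Li's family, up to $\widetilde{GL}{}_2^+(\mathbb R)$.*
2. *For $\operatorname{Im}u<0$ we have $\sigma_{u+1}=\tau\sigma_u$. The sheaf $\mathcal O_X$ is stable there, and its mass tends to $0$ as $u\to0$.*
3. *The rescaled family $\psi^{-1}\sigma_u$ extends holomorphically to $\psi=0$. Its value there is of Gepner type, that is, $\tau$ raises all phases by $2/5$ and preserves masses.*

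*These data define a holomorphic immersion $\widetilde{\mathcal M}_K\to\operatorname{Stab}(X)/\mathbb C$ of the orbifold universal cover. It is equivariant, with monodromies $\otimes\mathcal O(1)$, $T_{\mathcal O}$ and $\tau$.*

Thus the conjectured map exists on all of $\mathcal M_K$ and is an immersion. I do not prove that it is globally injective, which is a separate question of Torelli type.

**Corollary B.** *The stability condition of Gepner type on $X$ is unique up to $\mathbb C$. It lies in the component of $\operatorname{Stab}(X)$ containing Li's family, and $T_{\mathcal O}$ preserves this component.*

**Method.** On each half of $\mathcal M_K$ we encode the central charge by a cubic polynomial. We show that it comes from a stability condition whenever the roots are suitably placed (§§4–5). We then locate the roots for the periods (§6) and prove that the two constructions agree on $|\psi|=1$ (§7).

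In §4 we pass from $x^5$ to Fermat forms and then to linear sections, as [ALT] do for the Gepner point alone (see also [Wu]). The contraction theorem of §3 carries a whole region of stability conditions along this route. The use of interlacing polynomials is inspired by [BMS, §8] and [Li2].

## 2. Deforming stability conditions

All stability conditions $\sigma=(Z,\mathcal P)$ have the support property with respect to a fixed lattice. A *lift* of a continuous family of central charges is a continuous family of stability conditions with those charges. We use three standard facts [Br1, Br2, Ba].

- **(F1)** The map $\sigma\mapsto Z$ is a local homeomorphism of Hausdorff spaces. So a lift over a connected space is determined by one value. If every path in a continuous family lifts, with continuously varying initial point, then the lifts vary continuously.
- **(F2)** Let $Q$ be a real quadratic form that is nonnegative on $\sigma$-semistable classes. Let $Z_s$ be a path starting at $Z$, with $Q$ negative definite on each $\ker Z_s$. Then the path lifts, and $Q$ stays nonnegative on semistable classes [Ba, Theorem 1.2].
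- **(F3)** The support property is uniform on compact sets. Stability of an object is open and semistability is closed. The locus where a given class has a semistable representative is closed.

**Lemma 2.1.** *Suppose $Z=Z'$, $\mathcal P(>0)\subset\mathcal P'(>-1)$ and $\mathcal P'(>0)\subset\mathcal P(>-1)$. Then $\sigma=\sigma'$.*

*Proof.* Taking orthogonals gives $\mathcal P(\le1)\subset\mathcal P'(\le2)$ and $\mathcal P'(\le1)\subset\mathcal P(\le2)$. For $E\in\mathcal P(0,1]$, take a triangle $F\to E\to G$ with $F\in\mathcal P'(1,2]$ and $G\in\mathcal P'(\le1)$. Then $F\in\mathcal P(>0)$. Also $F\in\mathcal P(\le1)$, since it is an extension of $E$ by $G[-1]$. The two conditions on $Z(F)$ force $F=0$. So $\mathcal P(\le1)\subset\mathcal P'(\le1)$, and by symmetry the hearts agree. ∎

**Lemma 2.2.** *Suppose the slicings of $\sigma$ and $\sigma'$ have distance less than $1/4$.*

1. *If $\operatorname{Im}(Z'\bar Z)\ge0$ on $\sigma'$-semistable objects, then $\mathcal P(\phi)\subset\mathcal P'(\ge\phi)$. The same holds with both inequalities reversed.*
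2. *If $\operatorname{Im}Z=\operatorname{Im}Z'$, then $\mathcal P(0)=\mathcal P'(0)$.*

*Proof.* Let $E\in\mathcal P(\phi)$, and let $G\to E\to F$ define its last Harder–Narasimhan (HN) factor for $\sigma'$. Since $G[1]\in\mathcal P(>\phi)$, we have $F\in\mathcal P[\phi,\phi+\frac12)$. In case 1, and in case 2 with $\phi=0$, the $\sigma'$-phase of $F$ is therefore at least $\phi$. In case 2, $\operatorname{Im}Z'(E)=0$ then gives $E\in\mathcal P'(0)$. The reversed statement is dual. ∎

**Lemma 2.3.** *Let $a\le0\le b$ and $b-a<1$. Suppose that the ratios $Z'(E)/Z(E)$, for $\sigma$-semistable $E$, lie in a compact subset of $\{re^{i\pi\theta}:r>0,\ a\le\theta\le b\}$. Then the segment $Z_s=(1-s)Z+sZ'$ lifts to a path from $\sigma$ to some $\sigma'$, and $\mathcal P(\phi)\subset\mathcal P'[\phi+a,\phi+b]$.*

*Proof.* Choose a disc $|w-w_0|\le r$ that contains $1$ and all the ratios, but not $0$. It misses $(-\infty,0]$. Hence the form $Q_0=r^2|Z|^2-|Z'-w_0Z|^2$ satisfies $Q_0\le-c|Z|^2$ on every $\ker Z_s$, for some $c>0$. For large $C$ and small $\varepsilon$, (F2) applies to
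$$Q=Q_0+\varepsilon(C|Z|^2-\|\cdot\|^2).$$
So the segment lifts.

The same argument applies to $e^{-i\pi\theta}Z'$ for $\theta\in[a,b]$. By (F1), the endpoints are the rotations of $\sigma'$. For $\theta=a$, the form $Q_1=\operatorname{Im}(e^{-i\pi a}Z'\bar Z)$ is nonnegative on $\sigma$-semistable classes and vanishes on the kernels along the segment. Applying (F2) to $Q+NQ_1$ for all $N>0$ shows that $Q_1\ge0$ persists. Subdivide the segment and apply Lemma 2.2 to get the lower bound on phases. The upper bound follows from $\theta=b$. ∎

## 3. Asano contraction for stability conditions

Let $\Delta$ be the open unit disc. Asano [As] observed that if $g_{00}+g_{10}c_1+g_{01}c_2+g_{11}c_1c_2$ has no zero on $\Delta^2$, then $|g_{11}|\le|g_{00}|$. This does not apply directly to central charges, which may vanish where the object is unstable. We replace it by a maximum principle. If mass is penalized, an extremal object must be stable, and so it survives nearby.

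**Lemma 3.1.** *Suppose $Z^c=Z_0+cZ_1$ has a lift $\sigma_c$ over $\Delta$. Then every $\sigma_c$-semistable $E$ satisfies $|Z_1(E)|\le|Z_0(E)|$.*

*Proof.* Call a pair $(c,E)$ *bad* if it violates the conclusion, and suppose one exists. After shrinking and rescaling, we may assume that the lift extends to $\bar\Delta$. By (F3), the function $|Z^c(E)|^2/(1-|c|^2)$ attains its minimum on bad pairs.

At a minimum, $E$ is stable. Otherwise $Z_1(E)/Z^c(E)$ is a convex combination of the same ratios for its Jordan–Hölder factors. The set $\{w:|w|\le|1-cw|\}$ is a disc, so one factor is bad, and it has smaller mass.

Since stability is open, $c$ is a local minimum of $|c-c_E|^2/(1-|c|^2)$, where $c_E\in\Delta$ is the zero of $Z^c(E)$. This function increases strictly with the hyperbolic distance from $c_E$. So $c=c_E$, which is impossible. ∎

**Theorem 3.2.** *Suppose $Z^c=Z_{00}+c_1Z_{10}+c_2Z_{01}+c_1c_2Z_{11}$ has a lift $\sigma_c$ over $\Delta^2$. Then $|Z_{11}(E)|\le|Z_{00}(E)|$ for every $\sigma_0$-semistable $E$. Consequently $Z_{00}+cZ_{11}$ has a lift over $\Delta$ through $\sigma_0$, continuous in any further parameters.*

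*Proof.* We follow Ahlfors's proof of the Schwarz lemma. By rescaling and passing to a limit, we may assume that the lift exists on a bidisc of radius greater than $1$. For $c\in\Delta^2$ and $\sigma_c$-semistable $E$, write $g_{ij}=Z_{ij}(E)$ and $D=g_{00}g_{11}-g_{10}g_{01}$, and put
$$U=|g_{00}+c_2g_{01}|^2-|g_{10}+c_2g_{11}|^2,\qquad V=|g_{00}+c_1g_{10}|^2-|g_{01}+c_1g_{11}|^2,$$
$$\rho(c,E)=\frac{|D|^2(1-|c_1|^2)(1-|c_2|^2)}{UV}.$$
Lemma 3.1 on the larger discs gives $U,V\ge\delta|Z^c(E)|^2$ for a fixed $\delta>0$. By (F3), $\rho\le C(1-|c_1|^2)(1-|c_2|^2)$.

The function $\rho$ is invariant under scaling of $g$ and under the action of $SU(1,1)^2$ on $(c,g)$. So at any given point we may assume $c=0$ and $(g_{00},g_{10},g_{01},g_{11})=(1,a,b,d)$. Then
$$\rho=\frac{|d-ab|^2}{(1-|a|^2)(1-|b|^2)}.$$
For $R\ge1$ the set $\{|a|,|b|<1,\ \rho\le R^2\}$ is convex. Indeed, for a convex combination with weights $w_i$,
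$$d-ab=\sum w_i(d_i-a_ib_i)+\sum w_i(a_i-a)(b_i-b).$$
By Cauchy–Schwarz, this has modulus at most $R\sqrt{(1-|a|^2)(1-|b|^2)}$.

Suppose $\rho>1$ somewhere. Scale so that all masses are at least $1$. For small $\varepsilon>0$, the function $\rho\,|Z^c(E)|^{-\varepsilon}$ has supremum greater than $1$. By (F3) and the bound on $\rho$, it is attained at an interior pair $(c,E)$, and there $\rho>1$. By the convexity just proved, $E$ is stable: otherwise some factor has smaller mass and at least the same $\rho$.

So, with $E$ fixed, $\log\rho-\varepsilon\log|Z^c(E)|$ has a local maximum in $c$. The second term is pluriharmonic. In the normalized coordinates,
$$\partial_2\bar\partial_2\log\rho=|D|^2/U^2-1,\qquad \partial_1\bar\partial_1\log\rho=|D|^2/V^2-1 .$$
Both are at most $0$, so $\rho=|D|^2/UV\le1$, a contradiction.

Thus $\rho\le1$ everywhere. At $c=0$ this gives $|d|\le|ab|+\sqrt{(1-|a|^2)(1-|b|^2)}\le1$. The last assertion follows from Lemma 2.3 and (F1). ∎

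## 4. The Gepner region

In this section $W$ is a quintic form in $N\ge1$ variables with an isolated critical point, and $\zeta=e^{2\pi i/5}$. Let $\mathcal D(W)$ be the category of graded matrix factorizations, viewed as the graded singularity category of $\mathbb C[x_1,\dots,x_N]/W$. Let $\tau$ be the grading shift and let $k_j=\mathbb C(j)$.

The category $\mathcal D(W)$ is smooth and proper and is split-generated by the $k_j$. We have $\tau^5=[2]$, and the Serre functor is $\tau^{-N}[N]$. See [To1, §2] and [ALT, §2].

For $a=1,\dots,4$, let $h_a(M)$ be the Hilbert series of $M$ evaluated at $\zeta^{-a}$, so that $h_a(k_j)=\zeta^{aj}$. We use the rank four lattice $\Lambda(W)=\operatorname{im}(h_1,\dots,h_4)$. The $h_a$ are linear combinations of the $\chi(-,k_j)$. So for $N=5$ this is the numerical Grothendieck group of $X$.

For $f=\sum_{a=0}^3f_ax^a$ and $y\in\mathbb R$, put
$$Z_f=\sum f_ah_{a+1},\qquad \Theta_f(y)=e^{-3\pi iy/5}f(e^{2\pi iy/5}).$$
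Then $Z_f(k_j)=(-1)^j\Theta_f(j)$. Define
$$\mathcal G=\Big\{f=\prod_{l=1}^3(1-c_lx):c_l\in\Delta\Big\}.$$
For $f\in\mathcal G$, use the branch of $\arg f$ on $\bar\Delta$ that vanishes at $0$. Then $\arg\Theta_f$ has negative derivative, and it drops by $3\pi$ on every interval of length $5$.

**Theorem 4.1.** *The family $Z_f$ has a lift $\sigma_f=(Z_f,\mathcal P_f)$ over $\mathcal G$ with the following properties.*

- *(a) $\tau\mathcal P_f(\phi)=\mathcal P_{f(\zeta^{-1}x)}(\phi+2/5)$.*
- *(b) Each $k_j$ is stable of phase $\phi_j=j+\frac1\pi\arg\Theta_f(j)$.*
- *(c) Let $i:L\hookrightarrow\mathbb C^N$ be a nonzero linear subspace on which $W$ has an isolated critical point. Then the slicings $i_*^{-1}\mathcal P_f$ define a lift for $W|_L$ satisfying (a) and (b), and $i_*$ preserves stability.*

Call a lift *good* if it satisfies (a) and $k_0\in\mathcal P_1(0)$. We use the following form of Polishchuk's theorem [Po, Theorem 2.1.2].

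**(P)** Let $F:\mathcal D'\to\mathcal D$ be a dg functor between smooth proper idempotent complete categories. Suppose it has a left adjoint $G$ whose image split-generates $\mathcal D'$. If $FG\,\mathcal P(\phi)\subset\mathcal P(\ge\phi)$ for all $\phi$, then $F^{-1}\mathcal P$ is a slicing.

His theorem is applied to the ind-completions. There $F$ is conservative and reflects compactness, because a module over a smooth proper dg category is perfect when its values on generators are finite dimensional. Passing to $F^{-1}\mathcal P$ does not increase distances between slicings, so it preserves continuity.

### Step 1: the form $x^5$

Here $\mathcal D(x^5)\cong D^b(A_4)$. The indecomposable objects are the shifts of the $k_j$ and of the extensions $k_{j-1}\to M_j\to k_j$. For $f=1$ we take the stability condition of [Ta], in which all of them are stable and $k_j$ has phase $2j/5$.

Up to even shifts, this is the only stability condition of Gepner type with charge $h_1$. Indeed, the Serre functor raises phases by $3/5<1$. So HN filtrations split and every indecomposable is semistable. The phase of $k_0$ then determines all the others.

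By (F1), it suffices to lift each path $f(sx)$, $0\le s\le1$, while keeping property (b). This property is open. Suppose it holds for $s<s_0$. If $M_j$ is semistable, then $0\le\phi_j-\phi_{j-1}$, and this difference stays uniformly below $1$. So the masses of stable objects are bounded below, and the lift extends to $s_0$ by (F2). At $s_0$ the $k_j$ are semistable.

Suppose that one of them, say $k_0$, is not stable. It then has a proper indecomposable subobject in $\mathcal P(\phi_0)$. The nonzero maps to $k_0$ from other indecomposables give three triangles:
$$M_0\to k_0\to k_{-1}[1],\qquad k_1[-1]\to k_0\to M_1,\qquad M_2[-1]\to k_0\to M_{-1}[1].$$
The first two are excluded because $\phi_j-\phi_{j-1}<1$.

In the third case, $\phi_2\ge\phi_0+1$ and $\phi_{-2}\le\phi_0-1$. So $\arg\Theta_f$ drops by at most $\pi$ on each of $[-2,0]$ and $[0,2]$. Write
$$\operatorname{Im}\big(\Theta_f(y)/\Theta_f(0)\big)=-\sin(\pi y/5)\,w(y).$$
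Then $w$ is a trigonometric polynomial of degree one and period $5$. It is positive on $(-2,2)$ and has real zeros. Hence $w=B\sin^2(\pi(y-y_1)/5)-B'$ with $B>0$, $B'\ge0$ and $y_1\in[2,3]$. It follows that
$$w(2)/w(1)\le\sin^2(\pi/5)/\sin^2(2\pi/5).$$
But $Z_f(M_2)/Z_f(k_0)$ is real, which means that $w(2)/w(1)=\sin(\pi/5)/\sin(2\pi/5)$. This is a contradiction.

So the lift exists and satisfies (b). It satisfies (a) by (F1), and it is the only good lift.

### Step 2: products

Let $\mathcal C=\mathcal D(x^5)\otimes\mathcal D(W)$, with lattice $\Lambda(x^5)\otimes\Lambda(W)$. This is the category of factorizations of $x^5+W$ graded by $\mathbb Z^2/(5,-5)$ [BFK2]. Given $\sigma'$ on $\mathcal D(x^5)$ and $\sigma''$ on $\mathcal D(W)$, we construct $\sigma'\boxtimes\sigma''$ with charge $Z'\otimes Z''$.

Let $\omega$ be the phase of a $\sigma'$-stable object. The heart $\mathcal H=\mathcal P'[\omega,\omega+1)$ has four simple objects $S_a$. Let $\omega+b$ be their largest phase, so $b<1$.

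The $S_a$ can be ordered into a full exceptional collection. Indeed, write $S_a=N_a[n_a]$ with $N_a$ a quiver representation. If $\operatorname{Ext}^{>0}(S_a,S_c)\ne0$, then either $n_c<n_a$, or $n_c=n_a$ and $\operatorname{Ext}^1(N_a,N_c)\neq0$. For a Dynkin quiver this relation has no cycles.

Let $\mathcal Q(\phi)$ be the extension closure of the categories $S_a\boxtimes\mathcal P''(\phi)$. By the Künneth formula, there are no maps from higher to lower phase. For $a\neq c$ and $\phi>\phi'$ we also have
$$\operatorname{Ext}^1\big(S_a\boxtimes\mathcal P''(\phi),\,S_c\boxtimes\mathcal P''(\phi')\big)=0.$$
So we can decompose any object semiorthogonally, take HN filtrations of the components, and sort the factors by phase. Hence $\mathcal Q$ is a slicing. With the charge $S_a\boxtimes F\mapsto Z''(F)$ it has the support property.

Rotate by $\omega$ and apply Lemma 2.3. This gives a stability condition $(Z'\otimes Z'',\mathcal P^\omega)$ with
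$$\mathcal Q(\phi)\subset\mathcal P^\omega[\phi+\omega,\ \phi+\omega+b].$$
The charges of objects in $\mathcal P'(\omega)\boxtimes\mathcal P''(\phi)$ lie on the boundary ray of this sector. Therefore
$$\mathcal P'(\omega)\boxtimes\mathcal P''(\phi)\subset\mathcal P^\omega(\omega+\phi).\tag{2}$$

We claim that the result does not depend on $\omega$. Let $\omega'$ be the next phase, with slicing $\mathcal Q'$. Each simple object of its heart lies in $\mathcal H$ or in $\mathcal P'(\omega)[1]$. So $\mathcal Q'(\phi)$ has phases in $[\phi+\omega,\phi+\omega+1]$ for both $\mathcal P^\omega$ and $\mathcal P^{\omega'}$. Hence
$$\mathcal P^\omega(>\phi+\omega+1)\subset\mathcal Q'(>\phi)\subset\mathcal P^{\omega'}(>\phi+\omega),$$
and likewise with $\mathcal P^\omega$ and $\mathcal P^{\omega'}$ exchanged. Lemma 2.1 proves the claim.

The product is compatible with rotations and with both grading shifts $\tau_1,\tau_2$. It is continuous by (F1), since $\mathcal H$ can be chosen locally constant.

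### Step 3: from $W$ to $x^5+W$

Suppose $W$ has a good lift. To a polynomial $\sum F_{ab}x^ay^b$ associate the charge $\sum F_{ab}\,h_{a+1}\otimes h_{b+1}$ on $\mathcal C$. Steps 1 and 2 give a lift of $\prod_l(1-c_lx)(1-c_l'y)$ over $\Delta^6$.

Apply Theorem 3.2 to each of the three pairs $(c_l,c'_l)$ in turn. We obtain a lift of $\prod_l(1-c_lxy)$ over $\Delta^3$. By (F1) it is symmetric in the $c_l$, so it is a lift of $f(xy)$ over $\mathcal G$. It satisfies (a) for both $\tau_1$ and $\tau_2$, because it does so at $f=1$. In particular each member is fixed by $\tau_1\tau_2^{-1}$.

Let $\operatorname{Res}:\mathcal C\to\mathcal D(x^5+W)$ forget the finer grading, and let $\operatorname{Ind}$ be its right adjoint. Then
$$\operatorname{Ind}\operatorname{Res}=\bigoplus_{m=0}^4(\tau_1\tau_2^{-1})^m,\qquad (h_a\otimes h_a)\circ\operatorname{Ind}=5h_a .$$
By (P) with $F=\operatorname{Ind}$, and by (2), the form $x^5+W$ has a good lift. By induction, so does every Fermat form.

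### Step 4: linear sections

Take a good lift for $W$. By Lemma 3.1, replacing one parameter $\zeta c_l$ by $c_l$ multiplies the charge of a semistable object by $(1-v)/(1-\zeta v)$, for some $v$ with $|v|\le|c_l|$. This number has argument in $(-\pi/5,4\pi/5)$. Three applications of Lemma 2.3 give $\mathcal P_{f(\zeta x)}(\phi)\subset\mathcal P_f(>\phi-3/5)$. By (a),
$$\tau^{-1}\mathcal P_f(\phi)[1]\subset\mathcal P_f(>\phi).\tag{3}$$

Let $i$ be the inclusion of a hyperplane as in (c). There is a triangle $E\to i_*i^*E\to\tau^{-1}E[1]$, and $k_j$ is a summand of $i^*k_j$. Also $i_*$ commutes with $\tau$ and preserves the $h_a$ and the $k_j$. So (3) and (P) give a good lift on the hyperplane.

Next, let $F$ be stable of phase $\phi$ on the hyperplane, and let $E\subset i_*F$ be a stable subobject of the same phase. The adjoint map $i^*E\to F$ factors through the phase $\phi$ part $E'$ of $i^*E$. By (3), $i_*E'$ is a nonzero quotient of $E$, so it equals $E$. Thus $E'$ is stable and $E'\cong F$. Hence $i_*F$ is stable.

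By Bertini, any $L$ as in (c) is reached by a flag of such hyperplanes. Every quintic form is a sum of fifth powers of linear forms, so every $W$ is a linear section of a Fermat form and has a good lift. Finally, restrict this lift to a line on which $W\ne0$. We get the lift of Step 1, and (b) follows. This proves Theorem 4.1. ∎

## 5. The large volume region

We return to $X$. For a polynomial $p$ of degree at most $3$, let $Z^p$ be the numerical charge with $Z^p(\mathcal O(j))=p(j)$. Let $\operatorname{Coh}^\beta$ be the tilt of $\operatorname{Coh}X$ at slope $\beta$. We use the following part of [Li1, Theorem 1.3].

**Li's theorem.** *For $\alpha>\frac12$, $\beta,b\in\mathbb R$ and $a>\alpha^2/6+|b|\alpha/2$, there is a continuous family in $\operatorname{Stab}(X)$ with charges*
$$-\operatorname{ch}_3^\beta+bH\operatorname{ch}_2^\beta+aH^2\operatorname{ch}_1^\beta+i\big(H\operatorname{ch}_2^\beta-\tfrac{\alpha^2}2H^3\operatorname{ch}_0\big).$$
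*Its hearts are tilts of $\operatorname{Coh}^\beta$.*

By construction, $\otimes\mathcal O(1)$ acts on this family by $\beta\mapsto\beta+1$. Consider the cubics
$$p(j)=-\tfrac56(j-r_1)(j-r_2)(j-r_3),\qquad \operatorname{Im}r_l>0.$$
For these, $Z^p(\mathcal O_x)=-1$, and $\arg p$ increases by $3\pi$ along $\mathbb R$. Let $\mathcal S$ be the set of such $p$ for which the two zeros $\beta\pm\alpha$ of $\operatorname{Im}p$ are more than $1$ apart.

Li's inequality on $a$ says exactly that $\operatorname{Re}p(\beta-\alpha)<0<\operatorname{Re}p(\beta+\alpha)$. Acting by the contractible group of elements of $GL_2^+(\mathbb R)$ that fix $1\in\mathbb C$, we obtain a lift over $\mathcal S$ with the same hearts. We call it Li's lift.

Call $p$ *separated* if $\sum_l 2\arctan\frac1{2\operatorname{Im}r_l}<\pi$. Then $\arg p$ increases by less than $\pi$ on every interval of length $1$. In particular $p\in\mathcal S$.

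**Lemma 5.1.** *Let $p$ be separated and let $E$ be semistable for Li's lift at $p$. For every cubic $q$, the ratio $Z^q(E)/Z^p(E)$ lies in the convex hull of the values of $q/p$ on $\mathbb R\cup\{\infty\}$.*

*Proof.* Let $\phi$ be the phase of $E$, and write $e^{-i\pi\phi}p=U+iV$ with $U,V$ real. View these as binary cubics, and let $t_1<t_2<t_3\le\infty$ be the zeros of $V$. Since $Z^V(E)=0$, there are real numbers $n_i$ such that
$$Z^q(E)=\sum n_i\,q(t_i)/U(t_i)\quad\text{for all }q.$$
It suffices to show that $n_i\ge0$.

For $w\in\mathbb R_{>0}^3$, choose real cubics $U_w$, linear in $w$, with $U_w(t_i)=w_iU(t_i)$ and $U_{(1,1,1)}=U$. The cubic $U_w+iV$ has no zero on $\mathbb R\cup\{\infty\}$, so its roots stay in the upper half-plane. Let $\Sigma$ be the set of $w$ for which it is a multiple of an element of $\mathcal S$.

We claim that $\Sigma$ is connected and that its closure contains the coordinate rays. If $t_3=\infty$, then $\Sigma=\mathbb R_{>0}^3$. Otherwise, let $s_1<s_2$ be the zeros of the quadratic in the real span of $U_w$ and $V$. Partial fractions give
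$$w_i\,\frac{U(t_i)}{V'(t_i)}\ \propto\ \frac{(t_i-s_1)(t_i-s_2)}{\prod_{k\ne i}(t_i-t_k)}.$$
This identifies the rays in $\mathbb R^3_{>0}$ with the rectangle $(t_1,t_2)\times(t_2,t_3)$. The set $\Sigma$ corresponds to the convex subset $s_2-s_1>1$. The coordinate rays correspond to the corners $(t_i,t_k)$ with $i<k$, and $t_k-t_i>1$. This proves the claim.

Along paths in $\Sigma$, the charge of $U_w+iV$ lifts and has constant imaginary part. By Lemma 2.2, $E$ stays semistable of phase $0$. So $\sum n_iw_i>0$ on $\Sigma$, and hence $n_i\ge0$. ∎

Let $\mathcal L$ be the set of $p$ as above for which at least two roots have imaginary part greater than $\frac12$. Label the roots so that these include $r_2$ and $r_3$. Let $p^R$ be obtained by replacing $r_1$ with $r_1+iR$.

**Proposition 5.2.** *There is a lift over $\mathcal L$, equivariant under $\otimes\mathcal O(1)$. It agrees with Li's lift at $p$ whenever $p^R\in\mathcal S$ for all $R\ge0$.*

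*Proof.* For large $R$, the cubic $p^R$ is separated. The ratio $p/p^R$ has positive real part on $\mathbb R\cup\{\infty\}$. By Lemmas 5.1 and 2.3, the segment from $p^R$ to $p$ lifts, starting from Li's lift.

By (F1), the endpoint is independent of $R$ and continuous in the labelled roots. It is symmetric in $r_2,r_3$. The choice of $r_1$ is ambiguous only on the connected set where all $\operatorname{Im}r_l>\frac12$. There the resulting lifts agree, since they agree when all $\operatorname{Im}r_l$ are large. The remaining assertions follow from (F1). ∎

## 6. The periods

### 6.1. Two expansions

We have $A(s)=\prod_{k=1}^4\frac{\Gamma(s+k/5)}{\Gamma(k/5)\Gamma(s+1)}$, a product of beta integrals. So $A(s)=\int_0^\infty e^{-2\pi st}d\lambda(t)$ for $\operatorname{Re}s>-\frac15$, with $\lambda$ a probability measure.

Put $\xi(y)=y^3+5y$, so that $\chi(\mathcal O(j))=\frac56\xi(j)$. Then (1) reads
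$$Z_u(\mathcal O(j))=\tfrac56L(z,u-j),\qquad L(z,y)=\sum_{n\ge0}z^nL_n(y),\tag{4}$$
where
$$L_n(y)=\int\xi(y+it)e^{-2\pi nt}d\lambda(t)=\xi\Big(y+\frac{\partial_s}{2\pi i}\Big)A(s)\Big|_{s=n}.$$
For the Gepner side, put
$$c_k=\frac{5^k}{(k-1)!\,|\Gamma(1-k/5)|^5},\qquad F(w,v)=\sum_{n\ge0}w^n\big(c_{5n+1}-c_{5n+2}v+c_{5n+3}v^2-c_{5n+4}v^3\big).$$
Both series have terms $O(n^{-2})$, so they converge absolutely for $|z|\le1$ and $|w|\le1$.

**Lemma 6.1.** *For $u\in\Omega$ with $\operatorname{Im}u\le0$,*
$$Z_u=\tfrac{2\pi i}{5}\,\psi\, Z_f,\qquad f(x)=F(\psi^5,\psi x).\tag{5}$$
*Moreover $L(1,0)=F(1,1)=0$.*

Here we identify $D^b(X)$ with $\mathcal D(W)$ by Orlov's functor
$$\Psi(E)=\Big(\bigoplus_{n\ge1}R\Gamma(E(n))\Big)[1].$$
It sends $\mathcal O_X$ to $k_0$, and it identifies the two functors called $\tau$ [Or], [BFK1, Proposition 5.8].

*Proof.* This is the usual Mellin–Barnes argument. The rational function $R_E(q)=\sum_{n\ge0}\chi(E,\mathcal O(n))q^n$ vanishes at $\infty$. By Serre duality and the formula for $\Psi$, $R_E(\zeta^a)=-h_a(E)$. For $-1<\operatorname{Re}u<0$, the integral
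$$-\int_{-\frac1{10}-i\infty}^{-\frac1{10}+i\infty}R_E(e^{-2\pi is})A(s)e^{2\pi ius}\,ds$$
converges exponentially. On the lines $\operatorname{Re}s\in\frac12+\mathbb Z$ we have $A(s)=O(|s|^{-2})$.

If $\operatorname{Im}u\ge0$, move the contour to the right. The residues at $s=0,1,2,\dots$ give (4). If $\operatorname{Im}u\le0$, move it to the left. The poles are at $s=-k/5$ with $5\nmid k$, since $A$ vanishes to order four at the negative integers. Their residues give (5).

Finally, $Z_0(\mathcal O_X)$ is $2\pi i$ times the sum of the residues at $s=0,1,\dots$ of $(R_{\mathcal O}(e^{-2\pi is})+1)A(s)$. This function is a constant multiple of $5^{-5s}\Gamma(-s)^5/\Gamma(-5s)$. It has no other poles and is $O(|s|^{-2})$ on the circles $|s|\in\frac12+\mathbb N$. So $Z_0(\mathcal O_X)=0$. Letting $u\to0$ along $(-1,0)$ in (4) and (5) gives the last assertion. ∎

### 6.2. Location of the roots

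At the conifold point one root reaches the boundary of the allowed region. So estimates by absolute values do not suffice there, and we use signs.

**Lemma 6.2.** *Let $(b_n)_{n\geq1}$ and $(m_n)_{n\ge1}$ be positive, convex and summable, and let $m_0\in\mathbb R$. For $|z|\le1$ and real $|y|\le0.12$, suppose that*
$$\Phi(z,y)=-i\sum_{n\ge1}b_n(1-z^n)-y\Big(m_0-\sum_{n\ge1}m_nz^n\Big)+y^2r(z,y).$$
*Assume $\sum b_n\le b$, $\ m_0-\sum_{n\ge1} m_n\ge m$, $\ |r|\le R$, and $m-0.12R>\sqrt{2bR}$. Then $\Phi(z,y)\ne0$ for $z\ne1$.*

*Proof.* Write $\Phi=-iB-yM+y^2r$. By Fejér's theorem, a sine series with convex coefficients tending to $0$ is nonnegative on $[0,\pi]$. So $\operatorname{Im}B$ and $\operatorname{Im}M$ both have, weakly, the sign of $-\operatorname{Im}z$.

Suppose $\Phi=0$. Then $y\neq0$, since $\operatorname{Re}B>0$. The real part of the equation gives $\operatorname{Im}B/y\ge m-0.12R>0$. Hence $y\operatorname{Im}M\ge0$, and the imaginary part gives $\operatorname{Re}B\le Ry^2$. But $|B-b|\le b$, so
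$$(m-0.12R)^2y^2\le|B|^2\le2b\operatorname{Re}B\le2bRy^2,$$
a contradiction. ∎

We check convexity by the following criterion.

**(C)** Let $x_n=\int g(t)e^{-nt}d\nu(t)$, where $\nu\geq0$ and $g$ changes sign once, from $+$ to $-$. If $x_1>0$ and $x_1>2x_2$, then $(x_n)_{n\ge1}$ is positive and convex.

Indeed, if the sign changes at $t_*$, then $x_{n+1}\ge e^{-t_*}x_n$, so all $x_n$ are positive. The same inequality holds for the second differences, and the first of these is positive.

**Proposition 6.3.** *Let $z,w\in\bar\Delta\setminus\{1\}$.*

1. *The cubic $L(z,\cdot)$ has three roots with $\operatorname{Im}y<0$. Exactly two of them have $\operatorname{Im}y<-\frac12$.*
2. *The polynomial $F(w,\cdot)$ has no root in $\bar\Delta$.*

The displayed decimal values below are rounded evaluations of the closed formulas in §6.1.

*Proof of 1.* Write $L_n=a_ny^3+id_ny^2+m_ny+ib_n$ for $n\ge1$. With $x=y+\frac{5i\log5}{2\pi}$, we have $L_0=x^3+\frac52x-30i\,\pi^{-3}\sum_{k\ge1}k^{-3}$. Numerically,
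$$L_0=y^3+3.84225\,iy^2-2.42096\,y-0.06201\,i=(y+0.0267i)(y+0.7586i)(y+3.0569i),$$
$$L_1=0.0384\,y^3+0.0299\,iy^2+0.1804\,y+0.0478\,i,\qquad a_2=0.0116 .$$

The ratio $d_n/a_n$ is three times the mean of $t$ for the measure $e^{-2\pi nt}d\lambda$, so it decreases with $n$. Also $m_n\le5a_n$ and $b_n\le\frac53d_n$. Hence $m_2<0.06$ and $b_2<0.016$. The integrands $5-3t^2$ and $5t-t^3$ change sign once. So $(m_n)$ and $(b_n)$ are positive and convex by (C).

Next,
$$\frac{a_{n+1}}{a_n}=\prod_{k=1}^4\frac{n+k/5}{n+1}\le\Big(\frac{n+1/2}{n+3/2}\Big)^2,$$
so $\sum_{n\ge1}a_n\le\frac94a_1(\frac{\pi^2}2-4)<0.081$. Since $L(1,0)=0$, we have $\sum b_n=|L_0(0)|<0.063$. Therefore, with $\varrho=|y|$,
$$\sum_{n\ge1}|L_n(y)|\le T(\varrho):=0.063+0.405\varrho+0.064\varrho^2+0.081\varrho^3 .$$
We now exclude roots on two lines.

- For real $|y|\le0.12$, apply Lemma 6.2 with $b=0.063$, $m=2$ and $R=4.1$.
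- For real $|y|\ge0.12$, we have $|L_0(y)|\ge\varrho(\varrho^2+2.3)>T(\varrho)$.
- For $\operatorname{Im}y=-\frac12$, the factorization gives $|L_0(y)|\ge0.48\,\varrho^2\max(2.55,\varrho)$. The convex function $T(\varrho)/\varrho^2$ is at most $1.17$ on $[\frac12,2.55]$, and at most $0.24+0.081\varrho$ beyond. So again $|L_0|>T$.

The leading coefficient of $L(z,\cdot)$ never vanishes, and $\bar\Delta\setminus\{1\}$ is connected. So the roots are distributed as they are at $z=0$.

*Proof of 2.* We have $c_{k+5}/c_k=k^4/((k+1)(k+2)(k+3)(k+4))$ and
$$(c_1,c_2,c_3,c_4)=(2.33763,\ 3.41339,\ 1.16390,\ 0.05108).$$
Since $F(1,1)=0$, the function $\Phi(w,y)=-ie^{-3iy/2}F(w,e^{iy})$ has the form required in Lemma 6.2. Here $m_0=1.2944$ and $\sum b_n=F(0,1)<0.04$, and for $n\ge1$
$$b_n=-c_{5n+1}+c_{5n+2}-c_{5n+3}+c_{5n+4},\qquad m_n=\tfrac12\big(c_{5n+2}+c_{5n+3}-3c_{5n+1}-3c_{5n+4}\big).$$

Up to a positive constant, $c_k$ is $|\sin\frac{\pi k}5|^5$ times the value at $s=k/5$ of $\prod_{l=1}^4\Gamma(s)/\Gamma(s+l/5)$. This product is the Laplace transform of a positive measure. With $S_l=\sin^5(l\pi/5)$, the sequences $b_n$ and $m_n$ therefore have the form in (C), with
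$$g=S_2\sinh\tfrac t{10}-S_1\sinh\tfrac{3t}{10}\qquad\text{and}\qquad g=S_2\cosh\tfrac t{10}-3S_1\cosh\tfrac{3t}{10}.$$
We have $(b_1,b_2)=(0.0278,0.0053)$ and $(m_1,m_2)=(0.0911,0.0304)$. So both sequences are positive and convex.

From $c_{k+5}/c_k\le k^2/(k+5)^2$ we get
$$D_a:=\sum_{n\ge1}c_{5n+a}\le c_{5+a}\Big(1+\frac{(1+a/5)^2}{3/2+a/5}\Big).$$
Hence $D_1+D_4<0.055$ and $D_2+D_3<0.56$. Using $|e^{ix}-1-ix|\le x^2/2$, we may apply Lemma 6.2 with $b=0.04$, $m=1$ and $R=3.4$. This excludes roots $v=e^{iy}$ with $|y|\le0.12$.

The cubic $F(0,\cdot)$ is positive at $1$, $3$ and $19$, and negative at $2.25$ and near $+\infty$. So its roots are real and exceed $1$, $2.25$ and $19$ respectively. For $0.12\le|y|\le\pi$ this gives
$$|F(0,e^{iy})|\ge0.051\cdot1.25\cdot18\,|e^{iy}-1|\ge0.73|y|.$$
The terms with $n\geq1$ contribute at most $0.04+0.363|y|$, which is smaller. So there are no roots on the unit circle, and we conclude by deforming to $w=0$. ∎

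By (4) and (5), for $u\notin\mathbb Z$ the charge $Z_u$ is a nonzero multiple of a charge in $\mathcal L$ when $\operatorname{Im}u\ge0$. The charge given by (5) is a nonzero multiple of a charge in $\mathcal G$ when $\operatorname{Im}u\le0$. Over the interval $(-1,0)$ we thus have two lifts of the same family.

## 7. The two lifts agree

**Proposition 7.1.** *Over $-1<u<0$, the lifts given by Theorem 4.1 and Proposition 5.2 agree modulo $\mathbb C$.*

We join $Z_{-1/2}$, inside both regions, to a point where the hearts can be compared. By (F1), it is enough to prove agreement at that point.

### 7.1. A path in both regions

Put $x=j+\frac12$. By (4), $Z_{-1/2}$ is a positive multiple of the charge of
$$p=\tfrac56\big(-x^3+ex+i\kappa(x^2-\alpha^2)\big).$$
At $z=-1$, the series for the coefficients of $L$ alternate, with decreasing terms from $n=1$ on. The values of $L_0$ and $L_1$ give
$$2.4<e<2.8,\qquad 3.8<\kappa<4.1,\qquad 0<\alpha^2<0.03 .$$
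Keep $e$ fixed. First decrease $\kappa$ to $2$. Then increase $\alpha$ to a rational number slightly greater than $\frac12$. Call the endpoint $p_*$.

*The path lies in $\mathcal L$.* The roots of $p$ are $x=i\rho_l$, where the $\rho_l$ are the roots of $g(\rho)=\rho^3-\kappa\rho^2+e\rho-\kappa\alpha^2$. Along the path, $g(0)<0<g(\frac12)$, so we can take $\rho_1\in(0,\frac12)$. Then $\rho_2-\frac12$ and $\rho_3-\frac12$ have positive sum and positive product. Hence both have positive real part.

Moreover, $\alpha^2=\rho_1\rho_2\rho_3/(\rho_1+\rho_2+\rho_3)$ increases with $\rho_1$. So $p_*^R\in\mathcal S$ for all $R\geq 0$. The lift of Proposition 5.2 at $p_*$ is therefore Li's, and its heart is a tilt of $\operatorname{Coh}^{-1/2}$.

*The path lies in $\mathcal G$ up to scalars.* Write the charge as $\frac56Z_f$. Numerically,
$$k_0=\mathcal O,\quad k_1=\mathcal O(1)-5\mathcal O,\quad k_{-1}=\mathcal O(-1),\quad k_{-2}=\mathcal O(-2)-5\mathcal O(-1).$$
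Put $\gamma=\frac e2-\frac18$ and $\delta=\frac14-\alpha^2$. Then
$$\Theta_f=\gamma\pm i\kappa\delta\ \text{ at }x=\pm\tfrac12,\qquad \Theta_f=3+2\gamma\mp i\kappa(2-4\delta)\ \text{ at }x=\pm\tfrac32 .$$
Write $\Theta_f=\cos^3(\pi x/5)\,G(t)$, where $t=\tan(\pi x/5)$ and $G$ is a cubic. A multiple of $f$ lies in $\mathcal G$ exactly when $G$ has three roots in the lower half-plane. The four values show that $\operatorname{Re}G$ is even and $\operatorname{Im}G$ is odd.

The condition $\operatorname{Re}G(0)<0$ reads
$$\gamma\sin^2\tfrac{3\pi}{10}\cos\tfrac{3\pi}{10}<(3+2\gamma)\sin^2\tfrac\pi{10}\cos\tfrac\pi{10},$$
that is, $\gamma<3/\sqrt5$. This holds because $0<\gamma<1.275$. So $\operatorname{Re}G=C(t^2-t_0^2)$ with $C>0$ and $0<t_0<\tan\frac\pi{10}$.

Likewise $\operatorname{Im}G=-C't(t^2-t_1^2)$ with $C'>0$. Here $t_1\ge\tan\frac\pi{10}$ if $\delta\ge0$, and $t_0<t_1<\tan\frac\pi{10}$ if $\delta$ is slightly negative. The zeros interlace, so by the Hermite–Biehler theorem the roots of $G$ lie in the lower half-plane.

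At $p_*$, the function $\operatorname{Im}\Theta_f$ has three zeros with $|x|<\frac12$. So $\arg\Theta_f$ drops by more than $2\pi$ on $-1\le j\le0$. Consequently
$$\arg\Theta_f\text{ drops by less than }\pi\text{ on }0\le j\le4.\tag{6}$$

### 7.2. The heart at $p_*$

Let $\sigma=(Z^{p_*},\mathcal P)$ be the rescaled stability condition of Theorem 4.1. Normalize it so that the phase $\phi_0$ of $\mathcal O_X$ lies in $(-\frac12,0)$.

**Linear sections.** Let $Y=X\cap\mathbb P(L)$ be a smooth linear section, with $N=\dim L\in\{2,4\}$. By [Or], the functor $\Psi$ identifies $D^b(Y)$ with
$$\{E\in\mathcal D(W|_L):\operatorname{Hom}^\bullet(E,k_l)=0\text{ for }0\le l\le4-N\}.$$
By its formula, $\Psi$ commutes with pushforward to $X$.

We claim that this subcategory is closed under taking stable factors for the restriction of $\sigma$. Let $E'\to E\to E''$ be a triangle with $E\in D^b(Y)$, $E'\in\mathcal P(\ge\phi)$ and $E''\in\mathcal P(\le\phi)$. By Serre duality,
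$$\operatorname{Hom}(E',k_l[n])\cong\operatorname{Hom}(E'',k_l[n+1])\cong\operatorname{Hom}(k_{l+N}[n+1-N],E'')^\vee .$$
If this is nonzero, then $\phi_{l+N}+n+1-N\le\phi\le\phi_l+n$. So $\arg\Theta_f$ drops by at least $\pi$ on $[l,l+N]$, contrary to (6). This proves the claim, and $\sigma$ induces a stability condition on $D^b(Y)$.

**Points.** Every $x\in X$ lies on a line that meets $X$ in five distinct points. For this $Y$, the sheaf $\mathcal O_x$ is necessarily stable. By Theorem 4.1(c) it is $\sigma$-stable on $X$.

Its phase is an odd integer, because $Z^{p_*}(\mathcal O_x)=-1$. There are nonzero maps $k_0\to\mathcal O_x$ and $\mathcal O_x\to\mathcal O(-1)[3]=k_{-1}[1]$. Also $\phi_{-1}<\phi_0+2$. Hence the phase is $1$.

We recall the argument of [Br2, Lemma 10.1]. Suppose that all skyscraper sheaves on a smooth projective variety of dimension $n\ge2$ are stable of phase $1$. Any other stable $E\in\mathcal P(0,1]$ has $\operatorname{Hom}(E,\mathcal O_x[m])=0$ unless $0\le m\le n-1$. So it is a complex of vector bundles in degrees $[1-n,0]$. Hence all objects of $\mathcal P(0,1]$ have cohomology in these degrees, and their $\mathcal H^{1-n}$ is torsion free.

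**Surfaces.** Let $i:Y\hookrightarrow X$ be a smooth hyperplane section. By the preceding paragraph, the heart on $D^b(Y)$ is the tilt of $\operatorname{Coh}Y$ at a torsion pair whose free part consists of torsion-free sheaves. Moreover, $\operatorname{Im}Z^{p_*}(i_*G)$ is a positive multiple of $\deg G$. So for a slope-semistable torsion-free sheaf $G$ on $Y$,
$$\mu(G)<0\ \Rightarrow\ i_*G\in\mathcal P(-1,0],\qquad \mu(G)>0\ \Rightarrow\ i_*G\in\mathcal P(0,1].\tag{7}$$

**The threefold.** Let $E\in\mathcal P(0,1]$. Its cohomology lies in degrees $[-2,0]$, and $\mathcal H^{-2}(E)$ is torsion free.

Suppose $\mathcal H^0(E)$ has a torsion-free quotient of negative slope. Restricting to a general $Y$ gives a nonzero map $E\to i_*G$, with $G$ semistable and $\mu(G)<0$. This contradicts (7).

Suppose $\mathcal H^{-2}(E)$ has a subsheaf of slope greater than $-1$. For general $Y$, the lowest cohomology sheaf of $i^!E$ is $\mathcal H^{-2}(E)|_Y(1)$, in degree $-1$. It contains a semistable $G$ with $\mu(G)>0$. This gives a nonzero map $i_*G[1]\to E$, again contradicting (7).

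Hence $\mathcal P(0,1]\subset\langle\operatorname{Coh}^{-1/2}[1],\operatorname{Coh}^{-1/2}\rangle$. So the hearts of $\sigma$ and of Li's lift are both tilts of $\operatorname{Coh}^{-1/2}$, and the charges are equal. By Lemma 2.1 the two stability conditions coincide. This proves Proposition 7.1. ∎

## 8. Proofs of the main results

*Proof of Theorem A.* Propositions 5.2 and 6.3 lift (4) over $\{\operatorname{Im}u\ge0\}\setminus\mathbb Z$, equivariantly for $\otimes\mathcal O(1)$. For $\operatorname{Im}u\ge1$ the cubic is separated, so this is Li's lift.

Theorem 4.1 and Proposition 6.3 lift $\psi^{-1}$ times (5) over $\{|\psi|\le1\}\setminus\mu_5$. At $\psi=0$ this is a rescaling of the Gepner type condition $(Z_1,\mathcal P_1)$. After multiplication by $\psi=e^{-2\pi iu/5}$, property (a) becomes $\sigma_{u+1}=\tau\sigma_u$. Property (b) and Lemma 6.1 give the assertions about $\mathcal O_X$.

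By Proposition 7.1, after an even shift the two lifts agree over $(-1,0)$. They therefore define a continuous map on $\Omega$. It is holomorphic because $Z_u$ is.

The orbifold $\mathcal M_K$ is the union of the quotients of these two closed pieces by $\mathbb Z$ and by $\mu_5$, glued along the interval $(-1,0)$. So its fundamental group is $\mathbb Z*\mathbb Z/5$, and its universal cover is a tree of translates of the two pieces. Send the generators to $\otimes\mathcal O(1)$ and $\tau$ in $\operatorname{Aut}D^b(X)/[2]$, and extend the map equivariantly.

The monodromy around $u=0$ is $\tau\circ(\otimes\mathcal O(-1))=T_{\mathcal O}$. The components of $Z_u$ form a basis of solutions of the Picard–Fuchs equation, so the map is an immersion for $\psi\ne0$. It is an immersion at $\psi=0$ because $c_2\ne0$. ∎

*Proof of Corollary B.* Only uniqueness remains. Let $\sigma$ and $\sigma'$ be of Gepner type on $\mathcal D(W)$. Their charges are eigenvectors of $\tau$ with eigenvalue $\zeta$, so we may scale both to be $h_1$.

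We argue by induction on $N$; the case $N=1$ is in Step 1 of §4. By (P), both conditions restrict to a general hyperplane. After an even shift, the restrictions agree. So for $E\in\mathcal P(\phi)$,
$$i_*i^*E=\operatorname{Cone}(\tau^{-1}E\to E)\in\mathcal P'[\phi,\phi+\tfrac35].$$
The functor $\tau^{-1}$ lowers all $\sigma'$-phases by $\frac25$. Comparing the extreme HN phases in this triangle gives $E\in\mathcal P'[\phi-\frac35,\phi+\frac35]$. The same holds with $\sigma$ and $\sigma'$ exchanged, so $\sigma=\sigma'$ by Lemma 2.1. ∎

## References

- [ALT] A. Aravena, P. Liu, J. Tevelev, *Gepner stability conditions on hypersurface categories*, arXiv:2611.05350.
- [As] T. Asano, *Theorems on the partition functions of the Heisenberg ferromagnets*, J. Phys. Soc. Japan 29 (1970).
- [Asp] P. Aspinwall, *D-branes on Calabi–Yau manifolds*, arXiv:hep-th/0403166.
- [Ba] A. Bayer, *A short proof of the deformation property of Bridgeland stability conditions*, Math. Ann. 375 (2019).
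- [BFK1] M. Ballard, D. Favero, L. Katzarkov, *Orlov spectra: bounds and gaps*, Invent. Math. 189 (2012).
- [BFK2] M. Ballard, D. Favero, L. Katzarkov, *A category of kernels for equivariant factorizations, II*, J. Math. Pures Appl. 102 (2014).
- [BM] A. Bayer, E. Macrì, *The space of stability conditions on the local projective plane*, Duke Math. J. 160 (2011).
- [BMS] A. Bayer, E. Macrì, P. Stellari, *The space of stability conditions on abelian threefolds, and on some Calabi–Yau threefolds*, Invent. Math. 206 (2016).
- [Br1] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).
- [Br2] T. Bridgeland, *Stability conditions on K3 surfaces*, Duke Math. J. 141 (2008).
- [Br3] T. Bridgeland, *Spaces of stability conditions*, Proc. Sympos. Pure Math. 80 (2009).
- [Hi] Y. Hirano, *Derived Knörrer periodicity and Orlov's theorem for gauged Landau–Ginzburg models*, Compos. Math. 153 (2017).
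- [Ho] S. Hosono, *Central charges, symplectic forms, and hypergeometric series in local mirror symmetry*, arXiv:hep-th/0404043.
- [Li1] C. Li, *On stability conditions for the quintic threefold*, Invent. Math. 218 (2019).
- [Li2] C. Li, *A real reduction of stability conditions*, preprint (2025).
- [Li3] C. Li, *A remark on stability conditions on smooth projective varieties*, arXiv:2601.22994.
- [No] A. Nordskova, *Disconnected Stab(X) and infinitely many braid group orbits*, arXiv:2607.25391.
- [OAI] OpenAI, *A Gepner stability condition on every smooth quintic threefold*, preprint (2026), github.com/openai/math.
- [Or] D. Orlov, *Derived categories of coherent sheaves and triangulated categories of singularities*, Progr. Math. 270 (2009).
- [OY] G. Ouchi, T. Yoshida, *Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions*, arXiv:2610.41344.
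- [Po] A. Polishchuk, *Constant families of t-structures on derived categories of coherent sheaves*, Mosc. Math. J. 7 (2007).
- [Ta] A. Takahashi, *Matrix factorizations and representations of quivers I*, arXiv:math/0506347.
- [To1] Y. Toda, *Gepner type stability conditions on graded matrix factorizations*, arXiv:1302.6293.
- [To2] Y. Toda, *Gepner point and strong Bogomolov–Gieseker inequality for quintic 3-folds*, arXiv:1305.0345.
- [Wu] D. Wu, *Construction of stability conditions on some Kuznetsov components*, arXiv:2611.02388.
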